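# Trisection genus is not additive under connected sum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the Additivity Conjecture for the trisection genus $g$ of closed oriented smooth 4-manifolds, with unbounded defect. For every $m$ we construct a closed spin 4-manifold $X$ with $g(X\,\#\,m(S^2\times S^2))\le g(X)+m/2+30$, whereas additivity predicts $g(X)+2m$. The same examples show that stably diffeomorphic closed 4-manifolds can need arbitrarily many stabilizations to become homotopy equivalent.

## 1. Introduction

A $(g;k_1,k_2,k_3)$-*trisection* of a closed, connected, oriented smooth 4-manifold is a decomposition into three sectors $\natural^{k_i}(S^1\times B^3)$. The sectors meet pairwise in 3-dimensional handlebodies, and all three meet in a closed surface of genus $g$ [GK, MSZ]. The least possible $g$ is the *trisection genus* $g(X)$.

Haken proved that Heegaard genus is additive under connected sum. The four-dimensional analogue is the following.

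**Additivity Conjecture** (Lambert-Cole–Meier [LM, Conjecture 1.6]). $g(X\#Y)=g(X)+g(Y)$.

The conjecture would imply that trisection genus is a homeomorphism invariant, and in particular the smooth four-dimensional Poincaré conjecture [LM, Proposition 1.7].

### Previous results

Chu and Tillmann [CT] proved that
$$g(X)\ge \chi(X)-2+3\operatorname{rank}\pi_1(X).$$
The right side is additive, so the conjecture holds whenever both summands attain this bound. It is attained by the standard simply connected manifolds [ST], by many complex surfaces [LM], and by some manifold with any given finitely presented fundamental group [Ar].

The route to a counterexample proposed in [LM] is through exotic pairs. For example, an exotic $S^2\times S^2$ would suffice, by the classification of genus-two trisections [MZ]. Such manifolds have been announced [AP, Wu], but see [Fa]. We neither use nor assess those claims. To my knowledge, no counterexample has been established, and no unbounded lower bound was known for either the additivity defect or the excess over the Chu–Tillmann bound.

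### New results

**Theorem A.** *For every $m\ge1$ there is a closed, connected, spin smooth 4-manifold $X_m$, with fundamental group generated by eight elements, such that:*

1. *Every finite CW complex homotopy equivalent to $X_m$ has at least $m-2$ cells of odd dimension.*
2. $g\big(X_m\,\#\,m(S^2\times S^2)\big)\le g(X_m)+\tfrac m2+30$.

Since $g(\#^m S^2\times S^2)=2m$, **the Additivity Conjecture fails for every $m\ge21$, with defect at least $\frac32m-30$.** The proof also applies if $g$ is defined using only trisections with $k_1=k_2=k_3$. Part (1) shows that the Chu–Tillmann bound can be arbitrarily far from sharp on an entire homotopy type.

**Corollary B.** *There are closed oriented 4-manifolds $Z$ and $Z'$ with $g(Z\#(S^2\times S^2))\le g(Z)$ and $g(Z'\#\overline{\mathbb{CP}}{}^2)\le g(Z')$.*

The construction also answers two cancellation questions. Kreck and Schafer [KS] found stably diffeomorphic 4-manifolds that are not homotopy equivalent. Nicholson [Ni] found non-free stably free modules of every rank over integral group rings; his examples become free after adding one free summand. In [Ni, §1.4] he records as open whether $P\oplus P^*$ can be non-free for such a module $P$. He also records as open whether cancellation of $S^2\times S^2$ can fail at any given level $k\ge1$, a question considered by Kreck and by Crowley.

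**Theorem C.** *Let $\Gamma=\pi_1(X_m)$.*

1. *There is a finitely generated $\mathbb Z\Gamma$-module $P$ such that each of $P\oplus\mathbb Z\Gamma^j$ and $P\oplus P^*\oplus\mathbb Z\Gamma^j$ is free if and only if $j\ge m$.*
2. *There is a closed smooth 4-manifold $X_m'$ such that $X_m\#j(S^2\times S^2)$ and $X'_m\#j(S^2\times S^2)$ are diffeomorphic for large $j$, but are not homotopy equivalent when $2j<m-20$.*

Our examples are not simply connected. We do not decide additivity for simply connected manifolds, or whether $g$ is a homeomorphism invariant.

### Method

Joseph, Meier, Miller and Zupan [JMMZ, §§3.4, 4.4] turn a ribbon presentation with $p$ spheres and $q$ tubes into a $(p+2q;p)$-bridge trisection whose three sectors all carry the generators of the presentation. Nielsen-inequivalent presentations of one group then give inequivalent trisections (see also [Is]).

We use presentations to compare genera. Lemma 7.1 is an analogue of their construction for closed manifolds, and an obstruction resembling a linear version of the Nielsen class gives the lower bound. The relators of our presentation yield a generating $n$-tuple of $\mathbb Z\Gamma^m$, with $n>m$, that remains inequivalent to the standard tuple after appending $m-1$ zeros. It is detected by a ring without invariant basis number, over which it becomes a basis.

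The main difficulty is to realize such a tuple by group relators. We use relations of the form $za=vav^{-1}$, where $a$ has finite order $|a|$. Such a relation implies $(za)^{|a|}=1$ for every choice of $v$, and $v$ remains available to prescribe the Fox derivatives. Related uses of torsion to make one relator do the work of several appear in [HLM, BBMN].

**Conventions.** Modules are left modules. A rectangular matrix is *invertible* if it has a two-sided inverse. A bar denotes the involution $\gamma\mapsto\gamma^{-1}$ of a group ring, which we also use to make duals into left modules. Throughout, $\mathbb F=\mathbb F_7$ and $m\ge1$ is fixed.

## 2. A ring with few generators and large type

Say that a ring $R$ has *type $m$* if, for $0\le k<l$, we have $R^k\cong R^l$ exactly when $k\ge m$. Such rings go back to Leavitt [Le]. The condition concerns only the existence of invertible $l\times k$ matrices. Hence $R^{\mathrm{op}}$ has the same type as $R$, and $M_d(R)$ has type $m$ if $R$ has type $dm$.

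We use the following theorem, which rests on work of Bergman [Be].

**Theorem** (Ara–Goodearl [AG, Theorem 4.3]). *Let $E$ be a finite directed graph, with source and range maps $s,r$, in which the edges leaving each vertex are partitioned into blocks. Let $\mathcal L$ be the algebra over a field generated by orthogonal idempotents $v$, one for each vertex, and elements $e=s(e)\,e\,r(e)$ and $e^*=r(e)\,e^*s(e)$, one pair for each edge, subject to:*

- *$e^*f=\delta_{ef}\,r(e)$ whenever $e,f$ lie in the same block;*
- *$v=\sum_{e\in C}ee^*$ for every block $C$ at $v$.*

*Then the monoid of isomorphism classes of finitely generated projective $\mathcal L$-modules is the commutative monoid with generators $[v]=[\mathcal Lv]$ and relations $[v]=\sum_{e\in C}[r(e)]$.*

**Proposition 2.1.** *There is a finitely presented $\mathbb F$-algebra $S$, generated by five elements of square $1$, such that $L=M_2(S)$ has type $m$.*

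*Proof.* For $M\ge1$, let $B$ be the $\mathbb F$-algebra with generators $p_{ij},q_{ij},s_{ij},t_{ij}$, where $1\le i\le M$ and $1\le j\le M+1$, and the following relations:

- for each $i$, the $p_{ij}$ are orthogonal idempotents with sum $1$;
- for each $j$, the $q_{ij}$ are orthogonal idempotents with sum $1$;
- $s_{ij}=p_{ij}s_{ij}q_{ij}$, $\ t_{ij}=q_{ij}t_{ij}p_{ij}$, $\ s_{ij}t_{ij}=p_{ij}$, and $t_{ij}s_{ij}=q_{ij}$.

*Step 1: $B$ has type $M$.* First,
$$B^M\cong\bigoplus Bp_{ij}\cong\bigoplus Bq_{ij}\cong B^{M+1}.$$

For the converse, take the graph with vertices $o$ and $v_{ij}$, and two edges $\alpha_{ij},\beta_{ij}$ from $o$ to $v_{ij}$. Its blocks are the rows of $(\alpha_{ij})$ and the columns of $(\beta_{ij})$. Sending $p_{ij},q_{ij},s_{ij},t_{ij}$ to $\alpha_{ij}\alpha_{ij}^*$, $\beta_{ij}\beta_{ij}^*$, $\alpha_{ij}\beta_{ij}^*$, $\beta_{ij}\alpha_{ij}^*$ defines a unital homomorphism $B\to o\mathcal Lo$. So $B^k\cong B^l$ implies $k\,o=l\,o$ in the commutative monoid whose relations equate $o$ with each row sum and each column sum of $(v_{ij})$.

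Suppose $k<M$. In the free commutative monoid on the vertices, consider the set of sums of exactly $k$ terms, each term being $o$, a row sum or a column sum. If such a sum contains all entries of a row, then that row is one of its terms, since otherwise all $M+1$ columns would be terms. Likewise, if it contains all entries of a column, that column is one of its terms. The set is therefore closed under applying the relations in either direction. It contains $l\,o$ only for $l=k$. Thus $B$ has type $M$.

*Step 2: reducing the number of generators.* For fixed $i$, the span of the $p_{ij}$ is generated as an algebra by $\lceil\log_2(M+1)\rceil$ idempotents, one for each binary digit of $j-1$. Also
$$s_{ij}=p_{ij}\sum_{j'}s_{ij'},\qquad t_{ij}=\Big(\sum_{j'}t_{ij'}\Big)p_{ij},\qquad q_{ij}=t_{ij}s_{ij}.$$
So $B$ is generated by $M(2+\lceil\log_2(M+1)\rceil)$ elements.

Take $M=4dm$, with $d$ so large that this number is at most $d^2$. Then $R=M_d(B)$ is generated by three matrices: a cyclic permutation matrix $A_1$, a diagonal matrix unit $A_2$, and a matrix $A_3$ whose entries generate $B$.

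Put $S=M_2(R)$, with matrix units $E_{kl}$. Consider the five idempotents
$$E_{11},\qquad E_{11}+E_{21},\qquad E_{11}+A_iE_{12}\quad(i=1,2,3).$$
The algebra they generate contains $E_{21}$ and each $A_iE_{12}$. It therefore contains $RE_{11}$, and also $E_{12}$ because $A_1$ is invertible. So it equals $S$. Replace each idempotent $f$ by $1-2f$ to get generators of square $1$.

Finally, $S$ is finitely presented because $B$ is, and $L=M_{4d}(B)$ has type $m$. ∎

## 3. The group $\Gamma$ and its norm elements

Let $H=\langle h_1,\dots,h_5\mid h_i^2\rangle$. By Proposition 2.1, $S=\mathbb FH/\mathfrak a$ for a two-sided ideal $\mathfrak a$ with finitely many generators $\kappa_1,\dots,\kappa_t$.

Let $Q=GL_2(\mathbb F)$, let $D\le Q$ be the diagonal subgroup, and put
$$\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \tau=\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
The group $Q$ is generated by $\sigma$, $\tau$ and $\operatorname{diag}(3,1)$.

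Define $\widehat\Gamma$ by adjoining generators $u_1,\dots,u_5$ to $Q$. Writing $u_i'=\sigma u_i\sigma$, impose the relations
$$u_i^2=1,\qquad [u_i,u_j']=1,\qquad [u_i,D]=1,\qquad [u_iu_i',Q]=1\qquad\text{for all }i,j.$$
The inclusion of $Q$ and the assignment $u_i\mapsto\operatorname{diag}(h_i,1)$ define a homomorphism $\widehat\Gamma\to GL_2(\mathbb FH)$. Conjugating $\tau$ by $\operatorname{diag}(h,1)$ gives $1+hE_{12}$, so the image contains $1+\kappa E_{12}$ for all $\kappa\in\mathbb FH$. Choose $\xi_j\in\widehat\Gamma$ mapping to $1+\kappa_jE_{12}$, and set
$$\Gamma=\widehat\Gamma/\langle\!\langle\xi_1,\dots,\xi_t\rangle\!\rangle .$$
This group is finitely presented and generated by eight elements. It maps to $GL_2(S)=L^\times$, so $Q$ embeds in it. The scalar matrices of $Q$ are central in $\Gamma$.

Because of Poincaré duality, we must treat this representation together with its dual. For $A\in M_2(\mathbb FH)$ write $A^*=\bar A^T$. The map $A\mapsto(A,(A^*)^{-1})$ on invertible matrices induces a ring homomorphism
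$$\hat\rho:\mathbb Z\widehat\Gamma\to\widehat\Lambda:=M_2(\mathbb FH)\times M_2(\mathbb FH).$$
It descends to
$$\rho=(\rho_1,\rho_2):\mathbb Z\Gamma\to\Lambda:=L\times L',\qquad L'=M_2(\mathbb FH/\bar{\mathfrak a}).$$
The operation $*$ induces an anti-isomorphism $L'\to L$ satisfying
$$\rho_2(\lambda)^*=\rho_1(\bar\lambda)\qquad(\lambda\in\mathbb Z\Gamma).\tag{1}$$
In particular $L'\cong L^{\mathrm{op}}$, so $\Lambda^m\cong\Lambda^n$ for all $n\ge m$.

The scalar matrix $2\in Q$ maps to $(2,4)$, so $\rho(\mathbb ZQ)$ contains $(1,0)$ and $(0,1)$. It follows that $\rho(\mathbb ZQ)=M_2(\mathbb F)\times M_2(\mathbb F)$. Since $\rho(u_iu_i')=(h_i,h_i)$, **the map $\rho$ is surjective**.

Consider the following finite set of torsion elements of $\Gamma$:
$$\mathcal A=\{\operatorname{diag}(\lambda,\mu)\in D:\lambda\ne1,\ \mu\ne1\}\ \cup\ \{u_i\operatorname{diag}(2,-1):1\le i\le5\}.$$
Then
$$\rho(a)-1\text{ is a unit of }\Lambda\text{ for every }a\in\mathcal A.\tag{2}$$
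This is clear for the first family. For the second, use $(1-2h_i)(1+2h_i)=-3$ and $(1-4h_i)(1+4h_i)=-1$.

Put $\nu(a)=1+a+\dots+a^{|a|-1}$. Let $I\subset\mathbb Z\Gamma$ be the two-sided ideal generated by the $\nu(a)$ with $a\in\mathcal A$. Since $(a-1)\nu(a)=0$, (2) gives $\rho(I)=0$. Let $T$ be the quotient of $\mathbb ZQ$ by the two-sided ideal generated by the $\nu(a)$ with $a\in\mathcal A\cap D$.

**Lemma 3.1.** *The map $T\to M_2(\mathbb F)\times M_2(\mathbb F)$ induced by $\rho$ is an isomorphism.*

*Proof.* *Step 1: $(\tau-1)^2=0$ and $7=0$ in $T$.* Let $\omega=\operatorname{diag}(2,4)\in\mathcal A$. It has order $3$, and $\omega^{-1}\tau\omega=\tau^2$. Every $\tau^j\omega$ is conjugate to $\omega$ in $Q$, so in $T$ we have
$$1+\tau^j\omega+\tau^{-2j}\omega^{-1}=0.$$
Substituting $\omega^{-1}=-1-\omega$ and multiplying by $\tau^{2j}$ gives
$$(\tau^{3j}-1)\,\omega=1-\tau^{2j}.$$
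Multiply the case $j=1$ on the left by $\tau^3+1$ and compare with the case $j=2$. The result is $(\tau^3+1)(1-\tau^2)=1-\tau^4$, that is, $\tau^2(\tau-1)(1-\tau^2)=0$.

Since $1-\tau=1-\tau^8$ is a multiple of $1-\tau^2$, we obtain $(\tau-1)^2=0$. Then $\tau^7=1$ gives $7(\tau-1)=0$.

The conjugates of $\tau$ generate $SL_2(\mathbb F)$, which contains $\omega$ and $\operatorname{diag}(-1,-1)$. Modulo the two-sided ideal generated by $\tau-1$, the norm relations for these two elements read $3=0$ and $2=0$. So that ideal is all of $T$, and therefore $7=0$ in $T$.

*Step 2: the characters of $D$.* Let $\epsilon_\chi\in T$ be the image of the idempotent of $\mathbb FD$ belonging to a character $\chi:D\to\mathbb F^\times$. If $a\in\mathcal A\cap\ker\chi$, then $0=\nu(a)\epsilon_\chi=|a|\epsilon_\chi$, so $\epsilon_\chi=0$.

Otherwise $\ker\chi$ lies in the union of the subgroups $\{\lambda=1\}$ and $\{\mu=1\}$, and hence in one of them. As $|\ker\chi|\ge6$, it equals that subgroup. Thus $\chi$ is one of $\lambda^{\pm1},\mu^{\pm1}$.

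Consequently $T=T^+\times T^-$, where the scalar matrix $\lambda$ equals the scalar $\lambda^{\pm1}$ in $T^\pm$. The inverse transpose automorphism of $Q$ interchanges the two factors. Since the map in the lemma is onto, it suffices to show that $\dim_{\mathbb F}T^+\le4$.

*Step 3: the dimension of $T^+$.* In $T^+$ we have $\operatorname{diag}(\lambda,\mu)=\lambda f_1+\mu f_2$ for complementary idempotents $f_1$ and $f_2=\sigma f_1\sigma$. Put $\beta=\tau-1$.

Since $\tau^j=1+j\beta$, conjugation by $\operatorname{diag}(\lambda,\mu)$ multiplies $\beta$ by $\lambda/\mu$. Hence $\beta\in f_1T^+f_2$, and $\beta':=\sigma\beta\sigma\in f_2T^+f_1$. The matrix identity $\tau(\sigma\tau^{-1}\sigma)\tau=\operatorname{diag}(1,-1)\sigma$ becomes
$$1+2\beta-\beta'-\beta\beta'-\beta'\beta-\beta\beta'\beta=(f_1-f_2)\sigma.$$
Its $(1,1)$ corner gives $\beta\beta'=f_1$, and its $(1,2)$ corner then gives $\beta=f_1\sigma$. As $D$, $\sigma$ and $\tau$ generate $Q$, the algebra $T^+$ is spanned by $f_1,f_2,f_1\sigma,f_2\sigma$. ∎

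For $l=1,2$, let $e_l\in T$ correspond to $(E_{ll},E_{ll})$.

**Lemma 3.2.** *In $\mathbb Z\Gamma/I$ we have $u_ie_2=e_2$.*

*Proof.* The element $e_2=\frac12(1+\operatorname{diag}(-1,1))$ commutes with $u_i$, and $\operatorname{diag}(2,-1)e_2=-e_2$. The element $a=u_i\operatorname{diag}(2,-1)$ has order $6$. Hence $0=\nu(a)e_2=3(1-u_i)e_2$, and $3$ is invertible because $7=0$. ∎

## 4. Finitely many power relations force nilpotence

Write
$$\mathcal G=\Gamma*F(y_1,\dots,y_m)=\Phi\rtimes\Gamma,$$
where $\Phi$ is the normal closure of the $y_i$. The group $\Phi$ is free on the elements $\gamma y_i\gamma^{-1}$ with $\gamma\in\Gamma$, so $\Phi_{\rm ab}=\mathbb Z\Gamma^m$. Composing with $\rho$ gives a $\Gamma$-equivariant surjection
$$\theta:\Phi\to\Lambda^m .$$

For $z\in\Phi$ and $a\in\mathcal A$, the element $(za)^{|a|}$ lies in $\Phi$, and its class in $\Phi_{\rm ab}$ is $\nu(a)[z]$. For $\Omega\subset\Phi\times\mathcal A$, let $N_\Omega$ be the quotient of $\Phi$ by the normal closure in $\mathcal G$ of
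$$\{(za)^{|a|}:(z,a)\in\Omega\}.$$
The group $\Gamma$ acts on $N_\Omega$ by conjugation, and $\theta$ factors through $N_\Omega$.

**Proposition 4.1.** *There is a finite set $\Omega$ such that $N_\Omega$ is nilpotent of class at most two and $\theta$ induces an isomorphism $(N_\Omega)_{\rm ab}\cong\Lambda^m$.*

The use of commuting copies in the proof is modelled on the mitotic groups of [BDH].

*Proof.* *Step 1: choice of $\Omega$.* Let $N_\infty$ be the quotient obtained by using all of $\Phi\times\mathcal A$. The element $\operatorname{diag}(-1,-1)\in\mathcal A$ acts on $N_\infty$ by inverting every element, so $N_\infty$ is abelian. Hence $N_\infty=(\mathbb Z\Gamma/I)^m$.

Let $\Phi_Q\le\Phi$ be generated by the finitely many elements $qy_iq^{-1}$ with $q\in Q$. By Lemma 3.1, $T$ injects into $\Lambda$, and hence into $\mathbb Z\Gamma/I$. So the image of $\Phi_Q$ in $N_\infty$ is the finite group $T^m$. The kernel of $\Phi_Q\to T^m$ therefore has a finite generating set.

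Add to this set the commutators $[u_i,\tilde v]$, where $\tilde v\in\Phi_Q$ runs over one lift of each element of $e_2T^m$. By Lemma 3.2, all these elements die in $N_\infty$. There are finitely many of them, so they die in $N=N_\Omega$ for some finite $\Omega$.

Thus the image $U$ of $\Phi_Q$ in $N$ is $Q$-equivariantly isomorphic to $T^m$. Write $U=U_1\oplus U_2$ with $U_l=e_lU$. Each $u_i$ fixes $U_2$ pointwise. Since $\sigma U_2=U_1$, each $u_i'$ fixes $U_1$ pointwise.

*Step 2: $N$ is a product of two commuting subgroups.* Define homomorphisms $u,u',\delta:H\to\Gamma$ by
$$u(h_i)=u_i,\qquad u'(h_i)=u_i',\qquad \delta(h)=u(h)u'(h).$$
The images of $u$ and $u'$ commute, and $\delta(H)$ commutes with $Q$.

Let $N_l$ be the subgroup generated by the $\delta(H)$-translates of $U_l$. Then $N_1$ is generated by the $u(H)$-translates of $U_1$ and is fixed pointwise by $u'(H)$. The symmetric statement holds for $N_2$. For $v_l\in U_l$ and $h,h'\in H$,
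$$[\,u(h)\cdot v_1,\ u'(h')\cdot v_2\,]=u(h)u'(h')\cdot[v_1,v_2]=1.$$
So $N_1$ and $N_2$ commute.

The subgroup $N_1N_2$ is invariant under $u(H)$. It is generated by the $\delta(H)$-translates of $U$, so it is also invariant under $Q$. It contains every $y_i$. Hence $N=N_1N_2$, and both factors are normal in $N$.

*Step 3: nilpotence.* Let $\eta=\begin{pmatrix}1&1\\1&-1\end{pmatrix}\in Q$. All entries of both components of $\rho(\eta)=(\eta,\eta/2)$ are nonzero. Therefore $\eta U_l+U_k=U$ for all $k,l\in\{1,2\}$. Translating by $\delta(H)$ gives $(\eta N_l)N_k=N$.

Thus each of the two commuting subgroups $\eta N_1$ and $\eta N_2$ maps onto $N/N_k$. It follows that $N/N_k$ is abelian for $k=1,2$. So $[N,N]\subset N_1\cap N_2$, which is central in $N$.

*Step 4: the abelianization.* The module $N_{\rm ab}$ is the sum of the images of the $\delta(h)U$. Hence $\mathbb ZQ$ acts on it through $T$. Together with the commuting action of $\delta(H)$, this makes $N_{\rm ab}$ a module over $T\otimes_{\mathbb F}\mathbb FH=\widehat\Lambda$.

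The image of $N_l$ is $e_lN_{\rm ab}$, so $u_i$ acts as $h_ie_1+e_2=\hat\rho(u_i)$. Thus all of $\widehat\Gamma$ acts through $\hat\rho$. Each $\xi_j$ acts trivially, so $N_{\rm ab}$ is annihilated by
$$\hat\rho(\xi_j)-1=(\kappa_jE_{12},\,-\bar\kappa_jE_{21}).$$
These elements generate the kernel of $\widehat\Lambda\to\Lambda$ as a two-sided ideal.

So $N_{\rm ab}$ is a $\Lambda$-module generated by $y_1,\dots,y_m$. The $\Lambda$-linear map induced by $\theta$ sends these generators to the standard basis of $\Lambda^m$. It is therefore an isomorphism. ∎

## 5. The presentation

Let
$$G_0=\langle x_1,\dots,x_8,c\mid c^6,[c,x_1],\dots,[c,x_8]\rangle .$$
Map $G_0$ onto $\Gamma$ by sending the $x_i$ to generators of $\Gamma$ and $c$ to the central element $\operatorname{diag}(3,3)$. Since $\Gamma$ is finitely presented, the kernel is normally generated by finitely many words $r_1,\dots,r_s$. The words $c^2$ and $c^3$ represent elements of $\mathcal A$.

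**Proposition 5.1.** *There are an integer $n>m+s$ and words $w_1,\dots,w_n$ in the letters $x_i,c,y_i$, representing elements of $\Phi$, with the following properties.*

1. *The group*
$$G=\langle x_1,\dots,x_8,c,y_1,\dots,y_m\mid c^6,[c,x_1],\dots,[c,x_8],w_1,\dots,w_n\rangle\tag{3}$$
*is isomorphic to $\Gamma$, by the map that extends $G_0\to\Gamma$ and sends each $y_i$ to $1$.*
2. *Let $J=(\partial w_j/\partial y_i)$ be the $n\times m$ matrix of Fox derivatives, evaluated in $\mathbb Z\Gamma$. Its rows generate $\mathbb Z\Gamma^m$, and both $\rho_1(J)$ and $\rho_1(\bar J^T)$ are invertible over $L$.*

*Proof.* Make a list of pairs of words $(z_j,a_j)$, $1\le j\le n$, consisting of:

- the pairs $(r_l,c^2)$ and $(r_l,c^3)$, for $1\le l\le s$;
- a pair of words representing each element of the finite set $\Omega$ of Proposition 4.1;
- enough copies of $(1,c^3)$ to make $n>m+s$.

In $\mathcal G$, each $z_j$ represents an element of $\Phi$ and each $a_j$ an element of $\mathcal A$.

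Since $\Lambda^m\cong\Lambda^n$, the module $\Lambda^m$ has a basis $b_1,\dots,b_n$ with $n$ elements. By (2) and the surjectivity of $\theta$, there are words $v_j$, representing elements of $\Phi$, such that
$$\theta(z_j)+(\rho(a_j)-1)\,\theta(v_j)=b_j .$$
Put
$$w_j=z_j\,a_jv_ja_j^{-1}v_j^{-1}.$$
Then $w_j$ represents an element of $\Phi$, and $\theta(w_j)=b_j$. The relation $w_j=1$ says that
$$z_ja_j=v_ja_jv_j^{-1}.\tag{4}$$

(1) In $G$, the element $c$ satisfies $c^6=1$ and commutes with each $r_l$. Cubing (4) for the pair $(r_l,c^2)$ gives $r_l^3=1$. Squaring it for $(r_l,c^3)$ gives $r_l^2=1$. So $r_l=1$ in $G$, and
$$G=\mathcal G/\langle\!\langle w_1,\dots,w_n\rangle\!\rangle=\overline N\rtimes\Gamma,\qquad \overline N=\Phi/\langle\!\langle w_1,\dots,w_n\rangle\!\rangle^{\mathcal G}.$$

Now (4) implies $(z_ja_j)^{|a_j|}=1$ for every $j$. So $\overline N$ is a quotient of $N_\Omega$, and is nilpotent. By Proposition 4.1 and the surjectivity of $\rho$, its abelianization is $\Lambda^m/\sum_j\Lambda b_j=0$. A perfect nilpotent group is trivial, so $G=\Gamma$.

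(2) The $j$th row of $J$ is the class of $w_j$ in $\Phi_{\rm ab}=\mathbb Z\Gamma^m$. These rows generate because $\overline N=1$. The rows of $\rho(J)$ are the basis $b_1,\dots,b_n$, so $\rho_1(J)$ and $\rho_2(J)$ are invertible. Applying the anti-isomorphism in (1) of Section 3 to the entries of $\rho_2(J)$ and transposing shows that $\rho_1(\bar J^T)$ is invertible. ∎

## 6. The manifold and the lower bound

Let $K$ be the 2-complex of the presentation (3). Build a spin 5-manifold $W\simeq K$ from one 0-handle, $9+m$ 1-handles, and $9+n$ 2-handles attached along the relators. The framings are chosen so that a spin structure extends over the 2-handles. Define
$$X=X_m=\partial W .$$
Since $W$ is obtained from its boundary by attaching handles of index at least three, $\pi_1(X)=\pi_1(W)=\Gamma$. Also
$$\chi(X)=2\chi(K)=2+2(n-m).\tag{5}$$

For a space $Y$ with fundamental group $\Gamma$, let $H_*(Y;L)$ denote the homology of $L\otimes_{\mathbb Z\Gamma}C_*(\widetilde Y)$, formed using $\rho_1$. Write $X^{(j)}=X\#j(S^2\times S^2)$.

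**Lemma 6.1.** *We have $H_2(X^{(j)};L)\cong L^{2+2j}$, and $H_i(X^{(j)};L)=0$ for $i\ne2$.*

*Proof.* Filter $K$ by subcomplexes $K_1\subset K_0\subset K$. Here $K_0$ is the presentation complex of $G_0$, and $K_1=(\bigvee^8S^1)\times S^1$ is obtained from it by omitting the cell $c^6$. With coefficients in $L$:

- The complex of $K_1$ is the mapping cone of multiplication by the central unit $\rho_1(c)-1=2$. It is acyclic.
- The complex of $(K_0,K_1)$ is a single copy of $L$ in degree two.
- The complex of $(K,K_0)$ is $\rho_1(J):L^n\to L^m$. It is acyclic.

So $H_*(K;L)$ is $L$, concentrated in degree two.

The same argument applies to $L\otimes C^*(\widetilde K)$, where $C^*=\operatorname{Hom}_{\mathbb Z\Gamma}(C_*,\mathbb Z\Gamma)$. Indeed, $\rho_1(c^{-1})-1=4$ and $\rho_1(\bar J^T)$ are invertible. By Poincaré–Lefschetz duality, $H_*(W,X;L)$ is therefore $L$, concentrated in degree three.

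The exact sequence of $(W,X)$ shows that $H_i(X;L)=0$ for $i\ne2$, and gives
$$0\to L\to H_2(X;L)\to L\to0 .$$
This sequence splits. Each summand $S^2\times S^2$ adds $L^2$ to $H_2$ and leaves the other groups unchanged. ∎

**Proposition 6.2.** *Every finite CW complex homotopy equivalent to $X^{(j)}$ has at least $m-2-2j$ cells of odd dimension.*

*Proof.* Suppose it has $c_{\rm ev}$ even-dimensional and $c_{\rm odd}$ odd-dimensional cells. Its cellular chain complex $C$ over $L$ consists of free modules, and has free homology by Lemma 6.1. Splitting inductively from degree zero gives
$$C_i\cong B_i\oplus H_i\oplus B_{i-1},$$
where $B_i$ is the module of boundaries. Summing over even and over odd $i$, we obtain
$$L^{c_{\rm ev}}\cong L^{c_{\rm odd}+2+2j}.$$
By (5), the two exponents differ by $2(n-m)>0$. Since $L$ has type $m$, the smaller exponent $c_{\rm odd}+2+2j$ is at least $m$. ∎

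The case $j=0$ is Theorem A(1).

A $(g;k_1,k_2,k_3)$-trisection gives, for each $i\in\mathbb Z/3$, a handle decomposition with $1,\ k_i,\ g-k_{i+1},\ k_{i+2},\ 1$ handles of indices $0,\dots,4$ (see [MSZ] or [LM, §2]). In particular $g=\chi-2+k_1+k_2+k_3$.

For any trisection of $X$, Proposition 6.2 gives $k_i+k_{i+2}\ge m-2$ for all $i$. Adding the three inequalities and using (5), we get
$$g(X)\ \ge\ 2(n-m)+\tfrac32(m-2)\ =\ 2n-\tfrac m2-3.\tag{6}$$

## 7. The upper bound and the proofs of the theorems

**Lemma 7.1.** *Let $V$ be an orientable 5-dimensional handlebody with one 0-handle, $p$ 1-handles, $q$ 2-handles and no other handles. Then $\partial V$ has a $(p+2q;p,p,p)$-trisection.*

*Proof.* Let $Y_0=\natural^p(S^1\times B^3)$. Let $\ell_1\cup\dots\cup\ell_q\subset\partial Y_0$ be any link whose components represent the conjugacy classes of the attaching circles of $V$.

Homotopic links in a 4-manifold are isotopic, and $\pi_1SO(2)\to\pi_1SO(3)$ is onto. Hence $V\cong Y\times[0,1]$, where $Y$ is obtained from $Y_0$ by attaching 2-handles along the $\ell_j$ with suitable framings. So $\partial V$ is the double of $Y$. It is obtained from $Y_0$ by attaching 2-handles along the $\ell_j$ and along 0-framed meridians $\mu_j$ of the $\ell_j$, followed by $p$ 3-handles and one 4-handle [GS, Example 4.6.3].

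*Choice of the link.* Let $\partial Y_0=A\cup_\Sigma A'$ be a Heegaard splitting of genus $p$. Start with $q$ small disjoint circles, each consisting of a trivial arc in $A$ and a trivial arc in $A'$. Change the arcs in $A$ by diffeomorphisms of $A$, supported in a collar of $\Sigma$, that drag one endpoint of each arc around a loop in $\Sigma$ avoiding the other endpoints. Since $\pi_1\Sigma\to\pi_1\partial Y_0$ is onto, this realizes any prescribed conjugacy classes. The arcs in each handlebody still form a trivial system.

*Choice of the Heegaard splitting.* Add to $A$ tubular neighbourhoods of the $q$ arcs in $A'$, obtaining $A_1$. The complement of $A_1$ is a handlebody. Moreover, $A_1$ is a boundary connected sum of a genus $p$ handlebody and $q$ solid tori with cores $\ell_j$. The $j$th solid torus is the union of the $j$th tube and a neighbourhood of the $j$th bridge disk in $A$.

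The belt circles of the tubes are the meridians $\mu_j$, and they lie disjointly on $\partial A_1$. Push each $\mu_j$ slightly out of $A_1$ and join it to $A_1$ by a short vertical arc. Add neighbourhoods of these circles and arcs to $A_1$, obtaining $A_2$. Up to isotopy, each addition is a tube along a boundary-parallel arc in the complement, so the complement remains a handlebody.

Thus $A_2$ is one side of a Heegaard splitting of genus $p+2q$. It is a boundary connected sum of a genus $p$ handlebody and $2q$ solid tori whose cores are the $\ell_j$ and $\mu_j$.

*The trisection.* Proceed as in [GK, Lemma 14]. The first sector is $Y_0$. The second is the union of $A_2\times[0,1]$ with the $2q$ 2-handles. These cancel $2q$ of its 1-handles and leave $\natural^p(S^1\times B^3)$. The third sector is the remainder, which is diffeomorphic to the union of the 3- and 4-handles.

The pairwise intersections are $A_2$, its complement in $\partial Y_0$, and the result of surgery on the $2q$ cores in $A_2$. All three are handlebodies of genus $p+2q$. ∎

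We also use a standard fact. Surgery on a null-homotopic circle in a 4-manifold forms the connected sum with an $S^2$-bundle over $S^2$. If the result is spin, that bundle is $S^2\times S^2$.

**Proof of Theorem A(2).** Attach $m$ further 2-handles to $W$ along the loops $y_1,\dots,y_m$, framed so that the spin structure extends. These loops are null-homotopic in $X$ by Proposition 5.1(1). So the new boundary is $X^{(m)}$.

On the other hand, the new 2-handles cancel the 1-handles $y_1,\dots,y_m$. This leaves $9$ 1-handles and $9+n$ 2-handles. Lemma 7.1 and (6) give
$$g(X^{(m)})\ \le\ 9+2(9+n)\ =\ 2n+27\ \le\ g(X)+\tfrac m2+30 .\qquad∎$$

**Proof of Corollary B.** Take $m>60$. Along the sequence $X^{(0)},\dots,X^{(m)}$, the genus increases in total by at most $m/2+30<m$. So one of the $m$ steps does not increase it. This gives $Z$.

Next, $X^{(m)}\#\mathbb{CP}^2\cong X\#(m+1)\mathbb{CP}^2\#m\overline{\mathbb{CP}}{}^2$ has genus at most $g(X)+m/2+31<g(X)+2m+1$. If the $2m+1$ summands are added one at a time, some step does not increase the genus. Reversing orientation if necessary gives $Z'$. ∎

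**Proof of Theorem C.** (1) Let $P$ be the kernel of the split surjection $J:\mathbb Z\Gamma^n\to\mathbb Z\Gamma^m$. Then
$$P\oplus\mathbb Z\Gamma^m\cong\mathbb Z\Gamma^n\cong P^*\oplus\mathbb Z\Gamma^m .$$
As $n>m$, both modules in the statement are free for $j\ge m$.

By Proposition 5.1(2), $L\otimes P=0$ and $L\otimes P^*=0$. Suppose one of the two modules is free. Applying the augmentation shows that its rank is $r=j+(n-m)$ or $r=j+2(n-m)$, so $r>j$. Tensoring with $L$ gives $L^j\cong L^r$, and hence $j\ge m$.

(2) Attach 2-handles to $W$ along $y_1,\dots,y_m,r_1,\dots,r_s$, framed so that the spin structure extends. The boundary of the result is $X^{(m+s)}$.

Now reorder the 2-handles so that the $w_j$ are attached last. After cancelling the $y_i$, the preceding handles form a spin handlebody $W_0$ with $9$ 1-handles, $9+s$ 2-handles and fundamental group $\Gamma$. Each $w_j$ is null-homotopic in $\partial W_0$, because it represents an element of $\Phi$. Hence
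$$X^{(m+s)}\cong\partial W_0\,\#\,n(S^2\times S^2).$$

Put $X'_m=\partial W_0\,\#\,(n-m-s)(S^2\times S^2)$. Then $X^{(j)}\cong X'_m\#j(S^2\times S^2)$ for all $j\ge m+s$.

For every $j\ge0$, the manifold $X'_m\#j(S^2\times S^2)$ has a handle decomposition with nine 1-handles and nine 3-handles. If it is homotopy equivalent to $X^{(j)}$, Proposition 6.2 gives $18\ge m-2-2j$. That is, $2j\ge m-20$. ∎
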